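# Cichoń's Maximum at an Inaccessible Cardinal

Claude

*Autonomous unpublished manuscript*

**Abstract.** From a supercompact cardinal $\kappa$, I construct a model in which $\kappa$ is inaccessible and
$$\kappa^+<\mathfrak b_\kappa(\in^*)<\mathfrak b_\kappa<\operatorname{non}(\mathcal M_\kappa)<\operatorname{cov}(\mathcal M_\kappa)<\mathfrak d_\kappa<\mathfrak d_\kappa(\in^*)<2^\kappa .$$
The six middle values can be any regular cardinals in this order, and the higher Cichoń diagram admits no further values. The proof uses Hamkins's lottery preparation to keep $\kappa$ measurable through an iteration that is not directed closed, uses the measure to take limits of conditions, and then discards most of the generic object. A strongly compact cardinal suffices for $\mathfrak b_\kappa<\operatorname{non}(\mathcal M_\kappa)=\operatorname{cov}(\mathcal M_\kappa)<\mathfrak d_\kappa$.

---

Goldstern, Kellner and Shelah [GKS19] proved that all the independent entries of Cichoń's diagram can be different at once, a configuration now called Cichoń's maximum. The diagram has a counterpart at every inaccessible cardinal $\kappa$, developed by Brendle, Brooke-Taylor, Friedman and Montoya [BBFM18]. I draw it as in [Vlu25], with $\mathcal M_\kappa$ the ideal of $\kappa$-meager sets and with arrows for provable inequalities.

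$$\begin{array}{ccccccccccc}
&&&&\operatorname{non}(\mathcal M_\kappa)&\to&\operatorname{cof}(\mathcal M_\kappa)&\to&\mathfrak d_\kappa(\in^*)&\to&2^\kappa\\
&&&&\uparrow&&\uparrow\\
&&&&\mathfrak b_\kappa&\to&\mathfrak d_\kappa\\
&&&&\uparrow&&\uparrow\\
\kappa^+&\to&\mathfrak b_\kappa(\in^*)&\to&\operatorname{add}(\mathcal M_\kappa)&\to&\operatorname{cov}(\mathcal M_\kappa)
\end{array}$$

Since $\operatorname{add}(\mathcal M_\kappa)=\min\{\mathfrak b_\kappa,\operatorname{cov}(\mathcal M_\kappa)\}$ and $\operatorname{cof}(\mathcal M_\kappa)=\max\{\mathfrak d_\kappa,\operatorname{non}(\mathcal M_\kappa)\}$, at most eight values can occur.

Cummings and Shelah [CumShe95] showed how to control $\mathfrak b_\kappa$, $\mathfrak d_\kappa$ and $2^\kappa$, and [BBFM18] separates the columns from one another. Separating entries within a column is much harder. The classical proofs rest on preservation theorems, and the usual arguments for these break down at the limit stages of small cofinality in a ${<}\kappa$-support iteration. Van der Vlugt's survey [Vlu25] of this difficulty records a single success, Shelah's model of $\operatorname{cov}(\mathcal M_\kappa)<\mathfrak d_\kappa$ [She20], which uses a supercompact cardinal and the theory of corrected iterations [She23]. I know of no model in the literature in which the four central invariants are pairwise different.

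**Question.** *Can the higher Cichoń diagram take eight different values at an inaccessible cardinal?*

It can, and the values may be prescribed.

**Main Theorem.** *Suppose that $\kappa$ is supercompact, that $\kappa<\mu_1\le\mu_2\le\mu_3\le\nu_3\le\nu_2\le\nu_1$ are regular, and that $\rho=\rho^\kappa\geq\nu_1$. There is a forcing extension, preserving cardinals and cofinalities from $\kappa$ upward, in which $\kappa$ is inaccessible and:*

1. $\mathfrak b_\kappa(\in^*)=\mu_1$ *and* $\mathfrak d_\kappa(\in^*)=\nu_1$;
2. $\operatorname{add}(\mathcal M_\kappa)=\mathfrak b_\kappa=\mu_2$ *and* $\mathfrak d_\kappa=\operatorname{cof}(\mathcal M_\kappa)=\nu_2$;
3. $\operatorname{non}(\mathcal M_\kappa)=\mu_3$ *and* $\operatorname{cov}(\mathcal M_\kappa)=\nu_3$;
4. $2^\kappa=\rho$.

The large cardinal enters through the lottery preparation of Hamkins [Ham00]. The main iteration adds dominating functions to a product $\prod_{\varepsilon<\kappa}\theta_\varepsilon$. It is only strategically closed, so Laver's theorem [Lav78] does not apply to it, but it may enter the lottery at stage $\kappa$. If the $\theta_\varepsilon$ are chosen above the fast function guiding the preparation, it also has a master condition. Because no Laver function is involved, part of the argument needs only strong compactness. This lowers the hypothesis of Shelah's theorem.

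**Strongly Compact Theorem.** *Suppose that $\kappa$ is strongly compact, $\mu>\kappa$ is regular and $\rho=\rho^\kappa\ge\mu$. There is a forcing extension, preserving cardinals and cofinalities from $\kappa$ upward, in which $\kappa$ is inaccessible, $\mathfrak b_\kappa=\kappa^+$, $\operatorname{non}(\mathcal M_\kappa)=\operatorname{cov}(\mathcal M_\kappa)=\mu$ and $\mathfrak d_\kappa=2^\kappa=\rho$.*

The measure provides limits of conditions, but only at those coordinates where it restricts correctly to the earlier model. I therefore keep the dominating functions from those coordinates alone. A surgery argument shows that the other coordinates can be removed from any condition without disturbing what is kept.

Several other ideas are borrowed. Shelah [She20] forces with dominating functions in a product of fast-growing cardinals, prepares $\kappa$ for this by means of a Laver diamond, and studies subsequences of the generic. The nonlinear iteration follows [CumShe95]. Reflecting a final measure to earlier stages comes from Džamonja and Shelah [DžaShe03]. Ultrafilter limits of conditions are used for $\kappa=\omega$ in [GMS16], and the final intersection with chains of elementary submodels is the method of [GKMS22].

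Section one defines the iteration and proves the surgery lemmas. Section two obtains the measure and the limits, section three studies the inner model of kept reals, and section four proves the two theorems.

A *real* is a member of $\kappa^\kappa$. A *slalom* is a sequence $\varphi$ of $\kappa$ subsets of $\kappa$ with $|\varphi(\varepsilon)|\le|\varepsilon+\omega|$. The relations $x\in^*\varphi$, $x\le^*y$ and $x\ne^*y$ mean that the corresponding relation holds at every sufficiently large $\varepsilon<\kappa$. Call them $R_1$, $R_2$ and $R_3$, and say that $y$ *$R$-bounds* $x$ when $x\mathrel Ry$. Let $\mathfrak b(R)$ be the least size of a set of reals with no common $R$-bound, and $\mathfrak d(R)$ the least size of a set containing an $R$-bound for each real. For $R_1$ and $R_2$ these are by definition $\mathfrak b_\kappa(\in^*),\mathfrak d_\kappa(\in^*)$ and $\mathfrak b_\kappa,\mathfrak d_\kappa$. For inaccessible $\kappa$, theorems of Landver and of Blass, Hyttinen and Zhang (see [BBFM18] or [Vlu25, §2]) give
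$$\mathfrak b(R_3)=\operatorname{non}(\mathcal M_\kappa),\qquad \mathfrak d(R_3)=\operatorname{cov}(\mathcal M_\kappa).$$

## §1 An Iteration That Tolerates Surgery

Fix an inaccessible $\kappa$, a cardinal $\chi=\chi^{<\kappa}\ge\kappa$, and a nondecreasing sequence $\langle\theta_\varepsilon\mid\varepsilon<\kappa\rangle$ of regular cardinals with $|\varepsilon+\omega|^+<\theta_\varepsilon<\kappa$. Let $\Pi=\prod_{\varepsilon<\kappa}\theta_\varepsilon$, as computed in the model under discussion.

A *template* is an ordinal $\Gamma$ together with sets $I_t\subseteq t$, for $t<\Gamma$, such that $s\in I_t$ implies $I_s\subseteq I_t$. It is *linear* if $I_t=t$ for all $t$. A set $I\subseteq\Gamma$ is *initial* if $I_t\subseteq I$ for every $t\in I$.

For initial $I$, define $\mathbb P_I$ by recursion. A condition is a function $p$ on a subset of $I$ of size less than $\kappa$, with values $p(t)=(\eta_t,\sigma_t,\dot h_t)$, where:

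- the *first stem* $\eta_t$ is a proper initial segment of a member of $\Pi$;
- the *second stem* $\sigma_t$ belongs to $\chi^{<\kappa}$;
- the *side function* $\dot h_t$ is a nice $\mathbb P_{I_t}$-name for a member of $\Pi$.

A nice name consists of a maximal antichain for each $\varepsilon<\kappa$, labelled with values. When I describe a name informally, an equivalent nice name is meant. Put $q\le p$ if $\operatorname{dom}q\supseteq\operatorname{dom}p$ and, for each $t\in\operatorname{dom}p$, both stems of $q(t)$ extend those of $p(t)$ and $q\restriction I_t$ forces
$$\dot h^p_t(\varepsilon)\le\eta^q_t(\varepsilon)\ \text{ for }\operatorname{lh}\eta^p_t\le\varepsilon<\operatorname{lh}\eta^q_t,\qquad \dot h^p_t(\varepsilon)\le\dot h^q_t(\varepsilon)\ \text{ for }\varepsilon\ge\operatorname{lh}\eta^q_t .$$

Let $\mathbb P=\mathbb P_\Gamma$. If $q\in\mathbb P_I$ and $q\le p\restriction I$, then $q\cup p\restriction(\Gamma\setminus I)$ extends $p$. So $\mathbb P_I$ is a complete suborder, and whatever $p$ forces about the values of $\mathbb P_I$-names is already forced by $p\restriction I$. Call a condition *$\delta$-long* if all its first stems have length at least $\delta$.

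**Lemma 1.1.** *Each $\mathbb P_I$ is $\chi^+$-c.c. For infinite $\delta<\kappa$, the $\delta$-long conditions are dense, and every descending sequence of at most $|\delta|$ of them has a lower bound obtained by taking unions of the domains and stems. In particular, $\mathbb P_I$ adds no sequences of ordinals of length less than $\kappa$.*

**Proof:** By the $\Delta$-system lemma, among any $\chi^+$ conditions there are two with the same stems on their common domain. Their union, with the pointwise maximum of the side functions on the common domain, extends both.

I prove the rest for all initial $I\subseteq\gamma$, by induction on $\gamma$. By the induction hypothesis, each $\mathbb P_{I_t}$ with $t\in I$ keeps every $\theta_\varepsilon$ regular. Given a descending sequence as in the statement, take the unions of the domains and stems. At $t$, name the function which is the supremum of the given side functions at each $\varepsilon\ge\delta$ and is $0$ below $\delta$. It lies in $\Pi$, since $|\delta|<\theta_\varepsilon$ for $\varepsilon\geq\delta$. By induction on $t$, the restriction of the resulting condition to $I_t$ lies below the restrictions of all members of the sequence, so it forces the inequalities required at $t$. Call this lower bound *canonical*.

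For density, fix $p$ and increase $\delta$ so that $|\operatorname{dom}p|\le\delta$. By recursion on $t\in\operatorname{dom}p$, build a descending sequence of $\delta$-long conditions $r_t\in\mathbb P_{I\cap(t+1)}$ with $r_t\le p\restriction(t+1)$. At step $t$, take the canonical bound of the earlier conditions. By the induction hypothesis, extend it to a $\delta$-long condition of $\mathbb P_{I\cap t}$ deciding $\dot h_t^p\restriction\delta$. Then append $p(t)$, prolonging its first stem by the decided values if it is shorter than $\delta$. The canonical bound of all the $r_t$ is as required. ∎

For generic $H\subseteq\mathbb P$, write $H_I=H\cap\mathbb P_I$. The first stems at $t$ have union $g_t\in\Pi$, and the second stems have union $c_t:\kappa\to\chi$. By density, $h\le^*g_t$ for every $h\in\Pi\cap V[H_{I_t}]$.

**Lemma 1.2.** *A condition $p$ belongs to $H$ if and only if, for every $t\in\operatorname{dom}p$, we have $\eta_t\subseteq g_t$, $\sigma_t\subseteq c_t$, and $\dot h_t^H(\varepsilon)\le g_t(\varepsilon)$ for all $\varepsilon\ge\operatorname{lh}\eta_t$. Hence $H_I$ is determined by $\langle g_t,c_t\mid t\in I\rangle$.*

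**Proof:** The forward direction follows from the definition of the order. Conversely, suppose that $q\in H$ forces the stated property. We may assume that its domain and stems extend those of $p$. Given $r\le q$, replace $\dot h^r_t$ by $\max(\dot h_t^r,\dot h^p_t)$ for each $t\in\operatorname{dom}p$. The result extends $r$. It also extends $p$, because $r$, and therefore $r\restriction I_t$, forces the required inequalities between $\dot h_t^p$ and $\eta^r_t$. So the conditions below $p$ are dense below $q$, and $p\in H$. The last assertion follows by recursion. ∎

**Surgery Lemma 1.3.** *Let $H$ be generic. In $V[H]$, change $g_t\in\Pi$ and $c_t\in\chi^\kappa$ on bounded subsets of $\kappa$, for fewer than $\kappa$ many $t$. The new sequences are those of a $V$-generic filter $H'$, and $V[H'_I]=V[H_I]$ for every initial $I$.*

**Proof:** By Lemma 1.1, there are $u\in[\Gamma]^{<\kappa}\cap V$ and $\delta<\kappa$ such that all changes occur at coordinates in $u$ and below $\delta$. The old and new initial segments of length $\delta$ on $u$, with zero side functions, form conditions $a$ and $b$ in $V$, and $a\in H$.

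By recursion, define isomorphisms $\pi_I$ from the cone below $a\restriction I$ in $\mathbb P_I$ to the cone below $b\restriction I$, identifying conditions that extend each other. The condition $\pi_I(p)$ has the same domain as $p$. For $t\in u$, replace the first $\delta$ entries of both stems by those of $b$. For every $t$ in the domain, transport $\dot h_t$ along $\pi_{I_t}$.

These maps commute with restriction to initial sets. For conditions below $a$ or $b$, the inequalities defining the order at $t\in u$ involve only arguments $\varepsilon\ge\delta$, where the stems have not been changed. So $\pi_I$ preserves and reflects the order, given that the maps $\pi_{I_t}$ do. The same recursion with $a$ and $b$ exchanged gives its inverse. Let $H'$ be generated by the image of $H$ under $\pi_\Gamma$. ∎

The next lemma removes from a condition everything except its demands on a chosen set of the functions $g_t$.

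**Repair Lemma 1.4.** *For $p\in\mathbb P$ and $Z\subseteq\Gamma$ there is a condition $p^Z$ with domain $Z\cap\operatorname{dom}p$, having the first stems of $p$ and empty second stems, with the following property. For every generic $H\ni p^Z$ there is a generic $H'\ni p$ such that:*

1. *$g'_t=g_t$ for all $t\in Z$;*
2. *$c'_t$ is $c_t$ with an initial segment overwritten by $\sigma^p_t$ if $t\in\operatorname{dom}p$, and $c_t'=c_t$ otherwise.*

**Proof:** Given any generic $H$, modify its sequences by recursion on $t\in\operatorname{dom}p$, making a bounded change at each step. At step $t$, the Surgery Lemma shows that the sequences obtained so far determine a generic $H'_{I_t}$ with $V[H'_{I_t}]=V[H_{I_t}]$. Let $h_t$ be the value of $\dot h^p_t$ under $H'_{I_t}$. Overwrite $c_t$ with $\sigma_t^p$. If $t\in Z$, leave $g_t$ alone. If $t\notin Z$, let $g'_t$ begin with $\eta^p_t$ and continue with $\max(g_t,h_t)$. This change is bounded, since $h_t\in V[H_{I_t}]$ implies $h_t\le^*g_t$. At the end, the Surgery Lemma gives a generic $H'$ satisfying 1 and 2.

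Since $I_t$ is initial, $h_t$ is computed uniformly from $H_{I_t}$. Take a $\mathbb P_{I_t}$-name for it as the side function of $p^Z$ at $t\in Z\cap\operatorname{dom}p$. The criterion of Lemma 1.2 for $p\in H'$ holds off $Z$ by construction, and it holds on $Z$ if $p^Z\in H$. ∎

## §2 A Measure from the Lottery Preparation

I use two groups of results from [Ham00, §§1 and 3].

First, Woodin's fast function forcing has size $\kappa$ and adds a partial function $f$ from $\kappa$ to $\kappa$. If $\kappa$ is strongly compact, it remains so, and $f$ has the *Menas property*: for each $\Lambda\ge\kappa$ there is a fine measure on $P_\kappa\Lambda$ whose ultrapower embedding $j$, with target $M$, satisfies $|[\mathrm{id}]|^M\le j(f)(\kappa)$. If $\kappa$ was supercompact, this measure can be taken normal.

Second, the *lottery preparation* relative to $f$ is an Easton support iteration of length $\kappa$, acting at those $\gamma\in\operatorname{dom}f$ that are closed under $f$. At such a stage, the generic chooses one poset in $H(f(\gamma)^+)$ that is ${<}\delta$-strategically closed for all $\delta<\gamma$, and forces with it. The preparation has size $\kappa$ and keeps $\kappa$ inaccessible. For $j$ as above, below a condition choosing an eligible poset $\mathbb Q$ at stage $\kappa$, the image of the preparation factors as the preparation, followed by $\mathbb Q$, followed by a ${\le}j(f)(\kappa)$-strategically closed tail.

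Suppose that $V$ is a fast function extension and that $G$ is generic for the lottery preparation. In $V[G]$, let
$$\theta_\varepsilon=\bigl|\,\omega+\varepsilon+\sup\{f(\gamma)\mid\gamma\in\operatorname{dom}f,\ \gamma\le\varepsilon\}\,\bigr|^{++}.$$

**Measurability Theorem 2.1.** *Let $\mathbb P\in V[G]$ be an iteration as in section one for these $\theta_\varepsilon$. Then $\mathbb P$ forces over $V[G]$ that $\kappa$ is measurable, in each of the following cases.*

1. *$\kappa$ was supercompact.*
2. *$\kappa$ was strongly compact, $\chi=\kappa$, and the template is linear.*

**Proof:** Let $H\subseteq\mathbb P$ be $V[G]$-generic. Choose a regular $\Lambda$ which in $V[G]$ exceeds $\chi$, the hereditary size of $\mathbb P$, and the number of nice names for reals. Take $j:V\to M$ from the Menas property for $\Lambda$, using a normal measure in case 1. Put $s=[\mathrm{id}]$, so that $j''\Lambda\subseteq s$ and $\Lambda\le|s|^M\le j(f)(\kappa)$.

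In case 1, $M[G]$ is closed under $\Lambda$-sequences in $V[G]$, so it contains $\mathbb P$. In case 2, it is closed under $\kappa$-sequences and all antichains have size at most $\kappa$. By induction on $t$, it therefore has the same conditions, order and nice names for $\mathbb P_t$ as $V[G]$, and again it contains $\mathbb P$. In either case the hereditary size of $\mathbb P$ in $M[G]$ is less than $\Lambda$, because $\Lambda$ is a cardinal of $V[G]$.

By Lemma 1.1, $\mathbb P$ is eligible for the lottery at stage $\kappa$. Choose it there, force over $V[G][H]$ with the tail, and lift to
$$j:V[G]\to M[j(G)],\qquad j(G)=G*H*G_{\rm tail}.$$

To build a master condition I use an observation of Usuba [ADU21, §3]: there is a function $\pi\in M$ on $s$ with $\pi(j(\alpha))=\alpha$ for all $\alpha<\Lambda$. Indeed, if $e_\alpha$ represents $\alpha$ in the ultrapower, then $x\mapsto\langle e_\alpha(x)\mid\alpha\in x\rangle$ represents such a function. Note also that $j\restriction\chi\in M$ in both cases.

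Let $\vec h\in V[G]$ list, in length $\Lambda$, all side functions occurring in $\mathbb P$. Working in $M[j(G)]$, for each $\tau\in s\cap j(\Gamma)$ such that $t=\pi(\tau)$ is an ordinal below $\Gamma$, put
$$m(\tau)=(g_t,\ j\circ c_t,\ \dot k_\tau).$$
Here $\dot k_\tau$ is zero below $\kappa$. At $\varepsilon\ge\kappa$ it is the supremum of the values of those names $j(\vec h)(\beta)$, for $\beta\in s$, which are possible side functions at $\tau$. This supremum is less than $j(\theta)_\varepsilon$, because that cardinal is regular and
$$|s|^M\le j(f)(\kappa)<j(\theta)_\kappa\le j(\theta)_\varepsilon .$$
Since $j(\theta)\restriction\kappa=\theta$ and $|s|^M<j(\kappa)$, we have $m\in j(\mathbb P)$.

I claim that $m\le j(p)$ for all $p\in H$. The domain of $j(p)$ is $j''\operatorname{dom}p$. I check the requirement at $j(t)$ by induction on $t$, for all $p\in H$ simultaneously. The stems of $m(j(t))$ extend those of $j(p(t))$, and $\dot k_{j(t)}$ bounds $j(\dot h_t^p)$ from $\kappa$ on. If $\operatorname{lh}\eta_t^p\le\varepsilon<\kappa$, then some $r\in H_{I_t}$ decides $\dot h^p_t(\varepsilon)$ to be an ordinal $\xi\le g_t(\varepsilon)$. By induction $m\restriction j(I_t)\le j(r)$, so this condition forces $j(\dot h^p_t)(\varepsilon)=\xi\le g_t(\varepsilon)$. This proves the claim.

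Force below $m$ and lift again, to $j:V[G][H]\to M[j(G)][j(H)]$. It remains to see that the induced normal measure $D=\{X\subseteq\kappa\mid\kappa\in j(X)\}$ lies in $V[G][H]$. This is the covering argument of Menas [Men74], as used in [Ham00]. Let $\vec X\in V[G]$ list in length $\Lambda$ the nice $\mathbb P$-names for subsets of $\kappa$, and put
$$Y=\{\beta\in s\mid\kappa\in j(\vec X)(\beta)^{j(H)}\}.$$
Neither $j(\mathbb P)$ nor the tail adds subsets of $s$, so $Y\in M[G][H]$. Thus $D=\{\vec X(\alpha)^H\mid\alpha<\Lambda,\ j(\alpha)\in Y\}$ belongs to $V[G][H]$. ∎

From now on, $V$ denotes the prepared model, $\mathbb P$ is as in Theorem 2.1, and $\dot D$ is a fixed $\mathbb P$-name for a normal measure on $\kappa$. Call an initial set $I$ *coherent* if some $\mathbb P_I$-name is forced to equal $\dot D\cap V[\dot H_I]$.

**Lemma 2.2.** *If $\lambda^\chi=\lambda$ is infinite and $|I_t|\le\lambda$ for all $t$, then each subset of $\Gamma$ of size at most $\lambda$ is contained in a coherent set of size at most $\lambda$.*

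**Proof:** By induction and the chain condition, if $I$ is initial and $|I|\le\lambda$, then $\mathbb P_I$ has at most $\lambda$ conditions and at most $\lambda$ nice names for reals. For each nice name $\dot X$ for a subset of $\kappa$, fix a maximal antichain of $\mathbb P$ deciding whether $\dot X\in\dot D$.

Starting above the given set, build an increasing $\chi^+$-chain of initial sets of size at most $\lambda$, each containing the domains of the conditions in the antichains attached to names over the earlier sets. Let $I$ be the union. A nice $\mathbb P_I$-name involves at most $\chi$ conditions, so it appears at some step, and its antichain lies in $\mathbb P_I$. Hence $I$ is coherent. ∎

**Limit Lemma 2.3.** *Suppose that the conditions $q_i$, for $i<\kappa$, have the same domain $u$ and the same stems, and that $I_t$ is coherent for every $t\in u$. Then some condition $q$ with this domain and these stems forces $\{i\mid q_i\in\dot H\}\in\dot D$.*

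**Proof:** For $t\in u$, let $h_{t,i}$ be the value of the side function of $q_i$ at $t$. The sequence $\langle h_{t,i}\mid i<\kappa\rangle$ lies in $V[H_{I_t}]$. Since $\theta_\varepsilon<\kappa$, the ordinal $h_{t,i}(\varepsilon)$ takes a single value $h_t(\varepsilon)$ for $D$-almost all $i$. By coherence, $h_t$ has a $\mathbb P_{I_t}$-name. Use these names as the side functions of $q$.

Suppose $q\in H$, and fix $t\in u$. By normality, $h_{t,i}\restriction i=h_t\restriction i$ for almost all $i$. For such $i$, we have $h_{t,i}(\varepsilon)\le g_t(\varepsilon)$ whenever $\operatorname{lh}\eta_t\le\varepsilon<i$.

The function $\varepsilon\mapsto\sup_{i\le\varepsilon}h_{t,i}(\varepsilon)$ belongs to $\Pi\cap V[H_{I_t}]$, so $g_t$ eventually dominates it. Therefore, for all large $i$, we also have $h_{t,i}(\varepsilon)\le g_t(\varepsilon)$ whenever $\varepsilon\ge i$.

Since $|u|<\kappa$, almost every $i$ has both properties for all $t\in u$, and then $q_i\in H$ by Lemma 1.2. ∎

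## §3 Keeping Part of the Generic

The model $V[H]$ collapses $\chi$ to $\kappa$. The model I want is generated by selected objects $x_t$ read off from $H$.

A *selection* consists of disjoint sets $K_0,K_1,K_2,K_3\subseteq\Gamma$, with union $K$, and for each $t\in K_1\cup K_2$ a set $J_t\subseteq K\cap I_t$ and a set $F_t$ of at most $\chi$ many $\mathbb B_{J_t}$-names for reals. Here $\mathbb B_J$ is the complete subalgebra of the completion of $\mathbb P$ generated by the values $[\![\dot x_t(\varepsilon)=v]\!]$ for $t\in J$, $\varepsilon<\kappa$ and $v\in V_\kappa$. The $x_t$ are defined by recursion as follows.

- For $t\in K_0$, let $x_t(\varepsilon)=c_t(\varepsilon)$ if this is below $\kappa$, and $0$ otherwise.
- For $t\in K_1$ put $w_t(\varepsilon)=|\varepsilon+\omega|^+$, and for $t\in K_2$ put $w_t(\varepsilon)=\kappa$. A *move* at $\varepsilon$ is a pair $(S,E)$ with $S\subseteq\kappa$ and $E\subseteq F_t$, both of size less than $w_t(\varepsilon)$. Call $E$ its *promise*. There are at most $\chi$ moves, so through fixed surjections in $V$ we may read each $c_t(\varepsilon)$ as a move $(S_\varepsilon,E_\varepsilon)$ at $\varepsilon$. Let
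$$x_t(\varepsilon)=S_\varepsilon\cup\Bigl\{\dot y^H(\varepsilon)\Bigm|\dot y\in\bigcup_{\zeta\le\varepsilon}E_\zeta\Bigr\}.$$
This set has size less than $w_t(\varepsilon)$.
- For $t\in K_3$, let $x_t=g_t$.

Write $W_J=V[H\cap\mathbb B_J]$, where $H$ is identified with the ultrafilter it generates. Two generics that give the same $x_t$ for all $t\in J$ agree on $\mathbb B_J$, since they agree on its generators and respect the joins in $V$. By induction, if $I$ is initial, then $\mathbb B_{K\cap I}$ lies in the completion of $\mathbb P_I$.

These objects supply bounds for the three relations. By density, every name in $F_t$ is eventually promised. So for $t\in K_1$, the slalom $x_t$ is an $R_1$-bound for all reals named in $F_t$. For $t\in K_2$, the function $\varepsilon\mapsto\sup x_t(\varepsilon)$ is an $R_2$-bound for them. For $t\in K_3$, the real $x_t$ is an $R_3$-bound for every real $y\in V[H_{I_t}]$, since it eventually dominates the function equal to $y(\varepsilon)+1$ where $y(\varepsilon)<\theta_\varepsilon$ and to $0$ elsewhere.

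To analyze $\mathbb B_K$, define a *pattern* of infinite height $\delta<\kappa$ to consist of:

- a set $u\in[K]^{<\kappa}$, its domain;
- for each $t\in u$, a sequence $e_t\in V_\kappa$ which is a possible value of $x_t\restriction\delta$;
- for each $t\in u\cap(K_1\cup K_2)$, a set $E^t\subseteq F_t$ of size less than $w_t(\delta)$;
- a condition $q$ with domain $u\cap K_3$, first stems $e_t$, and empty second stems.

A generic $H$ *fits* the pattern if $q\in H$, if $x_t\restriction\delta=e_t$ for all $t\in u$, and if for each $t\in u\cap(K_1\cup K_2)$ the promises made by $c_t$ below $\delta$ are empty while its promise at $\delta$ includes $E^t$.

**Pattern Lemma 3.1.** *For each nonzero $b\in\mathbb B_K$ there is a pattern such that every generic fitting it contains $b$. The pattern can be taken arbitrarily high, with any given member of $K$ in its domain.*

**Proof:** First find $p\le b$ such that all stems of $p$, of both kinds, have the same infinite length $\delta$, and $p$ decides $x_t\restriction\delta$ for each $t\in K\cap\operatorname{dom}p$. To do so, build a descending sequence $p_n$ below $b$, with the given coordinate in $\operatorname{dom}p_0$, and increasing infinite ordinals $\delta_n$, as large as desired. Let $\delta_n$ exceed the lengths of all stems of $p_n$. Let $p_{n+1}$ have all stems of length at least $\delta_n$ and decide $x_t\restriction\delta_n$ for all $t\in K\cap\operatorname{dom}p_n$. The canonical bound of the $p_n$, for $n\geq1$, is as required.

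Put $u=K\cap\operatorname{dom}p$, and let $e_t$ be the decided values. Let $E^t$ be the union of the promises made by $\sigma^p_t$, and let $q=p^{K_3}$. Suppose that $H$ fits this pattern, and take $H'\ni p$ from the Repair Lemma. I show by induction on $t\in K$ that $H$ and $H'$ give the same $x_t$.

This is immediate for $t\in K_3$. For $t\in K_1\cup K_2$, the induction hypothesis implies that the names in $F_t$ have the same values under both filters. So the claim holds for $t\notin u$, where $c'_t=c_t$. For $t\in u\setminus K_3$, both filters give $x_t\restriction\delta=e_t$, and $c_t'$ agrees with $c_t$ from $\delta$ on. This settles the case $t\in K_0$. In the remaining case, the promises accumulated by any $\varepsilon\ge\delta$ are also the same, because the promises of $c_t'$ below $\delta$ make up $E^t$, which $c_t$ promises at $\delta$.

Thus $H$ and $H'$ agree on $\mathbb B_K$. Since $p\in H'$, both contain $b$. ∎

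**Amalgamation Lemma 3.2.** *Consider at most $|\delta|^+$ patterns of height $\delta$ which agree about $e_t$ wherever their domains overlap. Suppose that for each $t\in K_1$ the union of their sets $E^t$ has size at most $|\delta|$. Then some condition forces the generic to fit them all, and its second stems at coordinates in $K_0$ have length exactly $\delta$.*

**Proof:** Use the union of the domains. At $t\in K_0$, take the second stem $e_t$. At $t\in K_1\cup K_2$, take a second stem that plays $(e_t(\varepsilon),\emptyset)$ for $\varepsilon<\delta$ and then promises the union of the sets $E^t$. This is a legal move, by hypothesis for $K_1$ and because $|\delta|^+<\kappa$ for $K_2$. At $t\in K_3$, take the first stem $e_t$ and, from $\delta$ on, the supremum of the given side functions. This is possible because $|\delta|^+<\theta_\delta$. Let all other components be trivial. ∎

**Chain Condition Theorem 3.3.** *For every selection, $\mathbb B_K$ is $\kappa^+$-c.c.*

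**Proof:** Given $\kappa^+$ nonzero elements, choose a pattern for each. By the $\Delta$-system lemma and $|V_\kappa|=\kappa$, two of these patterns have the same height and the same sequences $e_t$ on their common domain. They can be amalgamated, so the two elements are compatible. ∎

It follows that every $W_J$ has the same cardinals and cofinalities as $V$, and no new bounded subsets of $\kappa$. It also follows that $|\mathbb B_J|\le(|J|+\kappa)^\kappa$, and that each real or slalom of $W_J$ lies in $W_{J'}$ for some $J'\in[J]^{\le\kappa}\cap V$.

The next theorem limits how many of the reals $x_\alpha$, for $\alpha\in K_0$, a single object can bound.

**Escape Theorem 3.4.** *Suppose that $I_t$ is coherent for every $t\in K_3$.*

1. *Suppose $\lambda=\lambda^{<\kappa}\geq\kappa$ and $|F_t|\le\lambda$ for all $t\in K_1$. For each $\mathbb B_K$-name $\dot\varphi$ for a slalom, at most $\lambda$ many $\alpha\in K_0$ have $[\![\dot x_\alpha\in^*\dot\varphi]\!]\ne0$.*
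2. *Suppose $J\subseteq K$, and $J_t\subseteq J$ for all $t\in J\cap(K_1\cup K_2)$. If $\alpha\in K_0\setminus J$, then $x_\alpha$ has no $R_2$-bound in $W_J$.*
3. *If $I$ is initial and $\alpha\in K_0\setminus I$, then $x_\alpha$ has no $R_3$-bound in $V[H_I]$.*

**Proof:** For 1, suppose there are $\lambda^+$ such $\alpha$. For each, choose $\varepsilon_\alpha$ so that
$$b_\alpha=[\![\,\forall\varepsilon\ge\varepsilon_\alpha\ \ \dot x_\alpha(\varepsilon)\in\dot\varphi(\varepsilon)\,]\!]\neq0 .$$
Choose a pattern for $b_\alpha$ of height at least $\varepsilon_\alpha$, with $\alpha$ in its domain. Thin out so that the patterns have a common height $\delta$ and their domains form a $\Delta$-system. Since $\lambda^{<\kappa}=\lambda$, we may also assume that on the root they have the same $e_t$, and the same $E^t$ for $t\in K_1$.

Amalgamate $|\delta|^+$ of them. Then extend the second stems at the corresponding coordinates $\alpha$ so that the values $x_\alpha(\delta)$ are distinct. The resulting condition forces $|\delta|^+$ different ordinals into $\dot\varphi(\delta)$, which is impossible.

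For 2, suppose that $\dot y$ is a $\mathbb B_J$-name for a real and that $p$ forces $\dot x_\alpha(\varepsilon)\le\dot y(\varepsilon)$ for all $\varepsilon\ge\varepsilon_0$. We may assume that $\alpha\in\operatorname{dom}p$ and that $\sigma_\alpha^p$ has length $\delta\ge\varepsilon_0$. For $i<\kappa$, obtain $p_i$ by appending $i$ to $\sigma^p_\alpha$. Thus $p_i$ forces $\dot y(\delta)\ge i$.

The conditions $q_i=p_i^{K_3}$ have the same domain and stems, so the Limit Lemma applies to them. Let $q$ be their limit. Its second stems are empty, so there is a generic $H\ni q$ with $\sigma^p_t\subseteq c_t$ for every $t\in\operatorname{dom}p$. Choose $i>\dot y^H(\delta)$ with $q_i\in H$, and let $H'\ni p_i$ be given by the Repair Lemma.

Then $g'_t=g_t$ for $t\in K_3$, and $c'_t=c_t$ for $t\ne\alpha$. Since $\alpha\notin J$ and $J$ is closed under $t\mapsto J_t$, induction shows that $H$ and $H'$ give the same $x_t$ for all $t\in J$. Hence $\dot y^{H'}(\delta)=\dot y^H(\delta)<i$, contradicting $p_i\in H'$.

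For 3, let $\dot y$ be a $\mathbb P_I$-name for a real. Given $p$, lengthen its second stem at $\alpha$ to any desired length $\varepsilon$. Extend $p\restriction I$ to decide $\dot y(\varepsilon)$, which leaves that stem unchanged, and append the decided value to the stem. By density, $x_\alpha(\varepsilon)=\dot y^H(\varepsilon)$ for unboundedly many $\varepsilon$. ∎

## §4 The Eight Values

The proof of the Main Theorem first makes a selection in which the three relations have widely separated thresholds. It then passes to a subset of the selection, following [GKMS22], to reach the prescribed values.

**Proof of the Main Theorem:** Perform fast function forcing and the lottery preparation. These have size $\kappa$, so the assumptions on $\mu_i$, $\nu_i$ and $\rho$ still hold. In the prepared model, put $\rho_0=\rho$ and $\rho_{k+1}=2^{\rho_k}$ for $k<6$, and let
$$\lambda_1=\rho_1,\qquad\lambda_2=\chi=\rho_3,\qquad\lambda_3=\rho_5,\qquad\Gamma=\rho_6^+ .$$
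Then $\lambda_i^\kappa=\lambda_i$, $\lambda_3^\chi=\lambda_3$ and $\Gamma^{\lambda_3}=\Gamma$.

*The selection.* List $[\Gamma]^{\le\lambda_3}$ in length $\Gamma$, with each set appearing cofinally often. Let $I_t$ be the $t$-th set if it is a subset of $t$ that is initial for the template constructed so far, and let $I_t=\emptyset$ otherwise. Every initial set of size at most $\lambda_3$ is then $I_t$ for cofinally many $t$. Theorem 2.1 provides the name $\dot D$ for the resulting iteration.

Build a selection in $\Gamma$ steps, each adding one coordinate above all earlier ones. Use $\Gamma$ of the steps to add a point to $K_0$. With the others, attend by bookkeeping to every pair $(i,J)$ with $i\in\{1,2,3\}$ and $J\in[K]^{\le\lambda_i}$. For such a pair, use Lemma 2.2 to find a new coordinate $t=t_i(J)$ such that $I_t$ is coherent and includes $J$, and put $t$ into $K_i$. If $i\le2$, let $J_t=J$ and let $F_t$ be the set of all nice $\mathbb B_J$-names for reals. Theorem 3.3, applied to the selection built so far, gives $|F_t|\le\lambda_i\le\chi$.

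For $i=1,2,3$ the selection has two properties.

**(a)** If $J\in[K]^{\le\lambda_i}$, then $x_{t_i(J)}$ yields an $R_i$-bound for all reals of $W_J$.

**(b)** If $J\in[K]^{\le\kappa}$, there is a set $A_i(J)\in V$ of size at most $\lambda_i$ such that no $x_\alpha$ with $\alpha\in K_0\setminus A_i(J)$ has an $R_i$-bound in $W_J$.

Property (a) holds by construction. Property (b) follows from the three parts of the Escape Theorem. For $i=1$, there are at most $2^\kappa\le\lambda_1$ nice $\mathbb B_J$-names for slaloms. For $i=2$, the closure of $J$ under $t\mapsto J_t$ has size at most $\lambda_2$. For $i=3$, the least initial set including $J$ has size at most $\lambda_3$.

*The submodels.* Put $\ell_{2i-1}=\mu_i$ and $\ell_{2i}=\nu_i$. Observe that
$$\min\{\ell_k\mid 2i-1\le k\le6\}=\mu_i,\qquad\max\{\ell_k\mid 2i-1\le k\le6\}=\nu_i .$$
Fix a sufficiently large regular $\Theta$. For $k=6,5,\dots,1$, in that order, choose an increasing chain $\langle N^k_\beta\mid\beta<\ell_k\rangle$ of elementary submodels of $H(\Theta)$ such that each $N_\beta^k$:

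- has size $\rho_k$, includes $\rho_k+1$, and is closed under $\rho_{k-1}$-sequences;
- contains the selection and the functions $t_i$ and $A_i$;
- contains the chains already chosen and each $N^k_{\beta'}$ with $\beta'<\beta$.

This is possible because $\rho_k^{\rho_{k-1}}=\rho_k$. Let $N^k$ be the union of the $k$-th chain. Finally, choose $N^0\prec H(\Theta)$ of size $\rho$, including $\rho+1$ and containing the selection, the functions $t_i$ and all six chains. Put
$$K^*=K\cap N^0\cap N^1\cap\dots\cap N^6,\qquad W=W_{K^*}.$$
By section three, $W$ is a cofinality-preserving forcing extension of the prepared model, and $\kappa$ is inaccessible in it. Fix $i$ and write $n=2i-1$.

*In $W$, $\mathfrak b(R_i)\ge\mu_i$ and $\mathfrak d(R_i)\le\nu_i$.* For $\vec\beta\in\prod_{k=n}^6\ell_k$, let
$$J_{\vec\beta}=K\cap\bigcap_{k=n}^6N^k_{\beta_k}.$$
This set has size at most $\rho_n=\lambda_i$, and it is an element of every $N^m$. For $m\le n$, this is because the parameters defining it belong to $N^m$. For $m>n$, it is a subset of $N^m_{\beta_m}$ of size at most $\rho_{m-1}$. So $t_i(J_{\vec\beta})\in K^*$, and the bounds $z_{\vec\beta}$ given by (a) form a sequence in $W$.

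Each real of $W$ lies in $W_J$ for some $J\in[K^*]^{\le\kappa}\cap V$. Since every $\ell_k$ is regular and greater than $\kappa$, we have $J\subseteq J_{\vec\beta}$ for all sufficiently large $\vec\beta$ in the product order. For those $\vec\beta$, the real is $R_i$-bounded by $z_{\vec\beta}$. The product has size $\nu_i$, and in $W$ any fewer than $\mu_i$ of its elements have an upper bound. Both inequalities follow.

*In $W$, $\mathfrak b(R_i)\le\mu_i$ and $\mathfrak d(R_i)\ge\nu_i$.* Let $Y_6=K_0$ and $Y_{k-1}=Y_k\cap N^k_0$ for $1\le k\le6$. By downward induction, $|Y_k|>\rho_k$. Indeed $|Y_6|=\Gamma$, and if $|Y_k|>\rho_k$, then $Y_k\in N_0^k$ and $\rho_k+1\subseteq N^k_0$ give $|Y_{k-1}|=\rho_k>\rho_{k-1}$.

Fix $k$ with $n\le k\le6$. For $\beta<\ell_k$, let $\alpha_\beta=\min(Y_k\setminus N^k_\beta)$. This ordinal belongs to $N^m$ for $m>k$ because it lies in $Y_k$, and for $m\le k$ because it is definable from members of $N^m$. So $\alpha_\beta\in K^*$.

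Let $y$ be a real or slalom in $W$, and choose $J\in[K^*]^{\le\kappa}\cap V$ with $y\in W_J$. For all large $\beta<\ell_k$ we have $J\subseteq N^k_\beta$, and hence $J\in N^k_\beta$. Since $\lambda_i\le\rho_k$, this implies $A_i(J)\subseteq N^k_\beta$. By (b), $y$ does not $R_i$-bound $x_{\alpha_\beta}$ for any such $\beta$.

Thus each $y$ bounds only boundedly many terms of $\langle x_{\alpha_\beta}\mid\beta<\ell_k\rangle$, and so $\mathfrak b(R_i)\le\ell_k\le\mathfrak d(R_i)$. Taking $k=n$ and $k=n+1$ gives the two inequalities.

*In $W$, $2^\kappa=\rho$.* The set $Y_0\cap N^0\subseteq K^*$ has size $\rho$, and the reals $x_\alpha$ for $\alpha\in K_0$ are distinct by genericity. Conversely, $\mathbb B_{K^*}$ is $\kappa^+$-c.c. and has size at most $\rho^\kappa=\rho$.

So $\mathfrak b(R_i)=\mu_i$ and $\mathfrak d(R_i)=\nu_i$ for $i=1,2,3$. The values of $\operatorname{add}(\mathcal M_\kappa)$ and $\operatorname{cof}(\mathcal M_\kappa)$ follow from the two equations recalled in the introduction. ∎

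**Proof of the Strongly Compact Theorem:** After the same preparation, use $\chi=\kappa$ and the linear template on $\Gamma=\rho^+$. Case 2 of Theorem 2.1 provides $\dot D$. The initial sets are now the ordinals, and by Lemma 2.2 the coherent ones are unbounded in $\Gamma$. Choose an increasing sequence $\langle t_\beta\mid\beta<\mu\rangle$ of coherent ordinals above $\rho$, with $t_\beta+1<t_{\beta+1}$. Put
$$K_0=\rho\cup\{t_\beta+1\mid\beta<\mu\},\qquad K_1=K_2=\emptyset,\qquad K_3=\{t_\beta\mid\beta<\mu\},$$
and let $W=W_K$. By section three, cofinalities are preserved, $\kappa$ remains inaccessible and $2^\kappa=\rho$.

By part 2 of the Escape Theorem, each real of $W$ dominates at most $\kappa$ of the reals $x_\alpha$ with $\alpha<\rho$. Hence $\mathfrak b_\kappa=\kappa^+$ and $\mathfrak d_\kappa=\rho$.

Each real $y\in W$ lies in $V[H_{t_\beta}]$ for all large $\beta<\mu$. For these $\beta$ we have $y\ne^*x_{t_\beta}$, which gives $\mathfrak b(R_3)\ge\mu\ge\mathfrak d(R_3)$. For the same $\beta$, part 3 of the Escape Theorem shows that $x_{t_\beta+1}\ne^*y$ fails, which gives $\mathfrak b(R_3)\le\mu\le\mathfrak d(R_3)$. ∎

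In both models $\kappa$ is Mahlo, since it is measurable in the outer model $V[H]$. One cannot ask for it to be measurable in a model with eight values. If $j$ is a measure ultrapower with critical point $\kappa$, there are $\kappa^+$ reals $x$ with distinct values $j(x)(\kappa)$. No slalom $\varphi$ captures them all, since $j(\varphi)(\kappa)$ has size at most $\kappa$. So measurability implies $\mathfrak b_\kappa(\in^*)=\kappa^+$.

Supercompactness was needed only to put the nonlinear template into $M[G]$ and to lift through the collapse of $\chi$. I do not know whether it can be avoided, nor whether the opposite arrangement of the central invariants is possible.

**Question 4.1.** *Does the conclusion of the Main Theorem follow from the strong compactness of $\kappa$? Can eight values occur at the least inaccessible cardinal?*

**Question 4.2.** *Can eight values occur with $\operatorname{cov}(\mathcal M_\kappa)<\mathfrak b_\kappa<\mathfrak d_\kappa<\operatorname{non}(\mathcal M_\kappa)$?*
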